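\documentclass[11pt]{article}
\usepackage{mathptmx}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\Z}{{\bf Z}}
\newcommand{\E}{{\bf E}}
\newcommand{\Prob}{{\bf P}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}

\title{The Perfect--Mirsky Conjecture for Matrices \\ Associated with Large Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the set of all eigenvalues of $n\times n$ doubly stochastic matrices for every sufficiently large $n$. It is the union of the regular polygons spanned by the $k$th roots of unity, $k\leq n$, as Perfect and Mirsky conjectured in 1965. The conjecture is known to fail for $n=5$, but we show that it holds for every $n$ within a fixed neighbourhood of the unit circle.
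\end{abstract}

\section{Introduction}

Davies and Incani \cite{DI} studied large directed graphs made of long one-way channels joined at a few junctions. They showed that almost all eigenvalues of the associated matrices approach certain curves, and that for adjacency matrices the only such curve is the unit circle. Here we ask where the eigenvalues of a large directed graph can lie when nothing is assumed about its shape. We prescribe only the number of vertices, and require that one unit of flow enters and leaves each of them.

Thus let $A$ be an $n\times n$ matrix with non-negative entries, and draw an edge $x\to y$ whenever $A_{x,y}>0$. We suppose that $A$ is doubly stochastic, so that all of its row and column sums equal $1$. The examples with rational entries are exactly the normalized adjacency matrices of regular directed graphs, with loops and multiple edges allowed. The problem is to find the set $\Omega_n$ of all eigenvalues of all such matrices.

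Cycles provide an obvious supply of eigenvalues. Let $\Pi_k$ be the convex hull of the $k$th roots of unity. Convex combinations of the powers of a cyclic permutation of length $k$ show that $\Omega_n$ contains
\[
\Gamma_n=\Pi_1\cup\Pi_2\cup\dots\cup\Pi_n .
\]
Perfect and Mirsky \cite{PM} conjectured that $\Omega_n=\Gamma_n$, and proved this for $n\leq 3$. Levick, Pereira and Kribs \cite{LPK} proved it for $n=4$, while Mashreghi and Rivard \cite{MR} found a counterexample for $n=5$. The computations of Harlev, Johnson and Lim \cite{HJL} suggest that $n=5$ is exceptional, but as far as we know the conjecture has not been decided for any $n\geq 6$. If the condition on the column sums is dropped, the answer was found by Karpelevich \cite{K}, following Dmitriev and Dynkin \cite{DD}. It is a larger region with curved sides.

We prove that
\[
\Omega_n=\Gamma_n\qquad\mbox{for all } n\geq 10^{100}
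\]
(Theorem~\ref{main}). For these $n$ we also find all graphs that have an eigenvalue of modulus less than $1$ on the boundary of $\Omega_n$. Each has a component that is a circulant of degree two (Theorem~\ref{rigid}). We do not settle the conjecture for $6\leq n<10^{100}$. However, we show that there is an absolute constant $\eta>0$ such that, for every $n$, the sets $\Omega_n$ and $\Gamma_n$ agree in the region $|\lambda|>1-\eta$ (Theorem~\ref{near}).

The proof starts from the following observation. Suppose that an eigenvector $z$ has $k$ non-zero coordinates, all of the same modulus, and write $A$ as an average of permutations $\sigma$. If $\sigma$ preserves the support of $z$ then the $k$ ratios $z_{\sigma(x)}/z_x$ have product $1$, and this forces their mean to lie in $\Pi_k$. The difficulty is that the moduli need not be equal. In Section~3 we use the random walk on the graph to show that there must be gaps between the moduli if the eigenvalue is not inside one of the polygons. One such gap isolates an outer layer of vertices. In Section~4 we show that a second gap, inside this layer, is impossible, and deduce that the layer is exactly a regular polygon.

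The numerical constants below are absolute, and we have not tried to optimize them.

\section{Polygons and some elementary inequalities}

We collect here three lemmas about complex numbers. Matrices do not enter until the next section. Arguments are taken in $(-\pi,\pi]$, and $\|t\|$ is the distance from a real number $t$ to the nearest integer.

Let $k\geq 3$ and $\beta=\pi/k$. Then
\begin{equation}\label{halfplanes}
\Pi_k=\{\lambda:\Re(\lambda e^{-i\gamma})\leq\cos\beta \mbox{ for all odd multiples $\gamma$ of $\beta$}\}.
\end{equation}
Hence the ray through $e^{2\pi i\alpha}$ leaves $\Pi_k$ at a point of modulus
\begin{equation}\label{ray}
\frac{\cos\beta}{\cos((1-2a)\beta)}\geq 1-4a\beta^2,\qquad\mbox{where } a=\|k\alpha\| .
\end{equation}
The inequality holds because the denominator is at least $1/2$ and exceeds the numerator by at most $2a\beta^2$.

We say that $\lambda$ is \emph{$n$-exposed} if $|\lambda|<1$ and $\lambda$ is not an interior point of $\Pi_k$ for any $k\leq n$. The powers of such a number can turn through prescribed angles while losing very little of their modulus.

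\begin{lemma}\label{powers}
Let $n\geq 4$, let $\lambda$ be $n$-exposed and put $\delta=1-|\lambda|$. There is a positive integer $N$ with $n\delta N\leq 79$ that has the following property. For every integer $m$ with $1\leq m\leq n/2$ there is a positive integer $j$ such that
\[
2mj\leq N\qquad\mbox{and}\qquad \frac{\pi}{2m}\leq|\arg(\lambda^j)|\leq\frac{\pi}{m}.
\]
\end{lemma}

\begin{proof}
Write $\lambda=|\lambda|e^{2\pi i\alpha}$. By Dirichlet's approximation theorem there is an integer $q$ with $1\leq q\leq n$ and $\xi=\|q\alpha\|\leq 1/n$. Put $k=q\lfloor n/q\rfloor$, so that $n/2<k\leq n$ and $\|k\alpha\|\leq k\xi/q$. Since $\lambda$ is not an interior point of $\Pi_k$, (\ref{ray}) gives
\[
0<\delta\leq\frac{4\pi^2\xi}{qk}\leq\frac{79\,\xi}{qn}.
\]
In particular $\xi>0$, and we put $N=\lfloor q/\xi\rfloor$. Given $m$, let $u=\lfloor 1/(2m\xi)\rfloor\geq 1$ and $j=uq$. Then $2mj\leq q/\xi$, and $\|j\alpha\|=u\xi$ lies between $1/(4m)$ and $1/(2m)$.
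\end{proof}

A sequence that takes few values cannot follow a slow rotation accurately.

\begin{lemma}\label{loops}
Let $\zeta_0,\dots,\zeta_{2m}$ be complex numbers of modulus at least $1/2$ that take at most $m$ distinct values. If $\mu\neq 0$ and $\pi/(2m)\leq|\arg\mu|\leq\pi/m$ then
\[
\sum_{l=0}^{2m-1}|\zeta_{l+1}-\mu\zeta_l|^2\geq\frac{1}{32m}.
\]
\end{lemma}

\begin{proof}
Put $\phi=\arg\mu$ and $\epsilon_l=\arg(\zeta_{l+1}/(\mu\zeta_l))$. The distance from $\zeta_{l+1}$ to the ray through $\mu\zeta_l$ is at least $|\epsilon_l|/(2\pi)$.

Regard the sequence as a walk on its set of values, and remove cycles as they are completed. This partitions the $2m$ steps into a path with fewer than $m$ steps and some cycles, each with at most $m$ steps. On a cycle with $u$ steps the sum of the $\epsilon_l$ is congruent to $-u\phi$ modulo $2\pi$. Since $u|\phi|\leq\pi$, this sum has modulus at least $u|\phi|$. Therefore $\sum_l|\epsilon_l|\geq m|\phi|\geq\pi/2$, and $\sum_l|\zeta_{l+1}-\mu\zeta_l|\geq 1/4$. The Cauchy--Schwarz inequality completes the proof.
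\end{proof}

The last lemma is a stable form of the observation made in the introduction.

\begin{lemma}\label{cosine}
Let $k\geq 50$ and $\beta=\pi/k$. If $\theta_1,\dots,\theta_k\in[-\pi,\pi]$ and $\sum_x\theta_x\geq\pi$ then
\[
\sum_x(\theta_x-\beta)^2\leq 10\sum_x(\cos\beta-\cos\theta_x).
\]
\end{lemma}

\begin{proof}
If $|u|\leq\pi+\beta$ then $1-\cos u\geq u^2/6$ and $u-\sin u\leq u^2$. Since $\frac16\cos\beta-\sin\beta\geq\frac1{10}$, we obtain
\begin{align*}
\cos\beta-\cos(\beta+u)&=u\sin\beta+(1-\cos u)\cos\beta-(u-\sin u)\sin\beta\\
&\geq u\sin\beta+u^2/10 .
\end{align*}
Put $u=\theta_x-\beta$ and sum over $x$. The sum of the linear terms is non-negative.
\end{proof}

\section{Random Walk on a Directed Graph}

Throughout this section $n\geq 10^{100}$, $A$ is an $n\times n$ doubly stochastic matrix, and $Az=\lambda z$, where $z\neq 0$ and $\lambda$ is $n$-exposed. The numbers $\delta$ and $N$ are those of Lemma~\ref{powers}. We put $r_x=|z_x|$, and we normalize $z$ and label the vertices so that
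\[
1=r_1\geq r_2\geq\dots\geq r_n .
\]

Let $X_0,X_1,\dots$ be the Markov chain with transition matrix $A$. We write $\Prob_x$ and $\E_x$ for probabilities and expectations when $X_0=x$, and we write $z(x)$ for $z_x$ when convenient. Since the column sums of $A$ equal $1$, every function $F$ satisfies
\begin{equation}\label{stationary}
\sum_x\E_xF(X_t,X_{t+1})=\sum_{x,y}A_{x,y}F(x,y)\qquad(t\geq 0).
\end{equation}
The eigenvalue equation says that $Z_t=\lambda^{-t}z(X_t)$ is a martingale. Its variance at time $N$ is
\[
V_x=\E_x|Z_N-Z_0|^2=|\lambda|^{-2N}\,\E_x[r(X_N)^2]-r_x^2 .
\]

\begin{lemma}\label{variance}
For $1\leq k\leq n$ we have
\begin{equation}\label{budget}
\sum_{x\leq k}V_x\leq 240\,k/n .
\end{equation}
If $J$ is a set of at most $n/2$ vertices, and $r_y\geq 1/2$ for all $y\in J$, then
\begin{equation}\label{stay}
\Prob_x(X_0,\dots,X_N\in J)\leq 32\,\#(J)\,V_x .
\end{equation}
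\end{lemma}

\begin{proof}
The numbers $u_y=\sum_{x\leq k}(A^N)_{x,y}$ lie in $[0,1]$ and have sum $k$, so $\sum_yu_yr_y^2\leq\sum_{y\leq k}r_y^2$. Hence
\[
\sum_{x\leq k}V_x\leq(|\lambda|^{-2N}-1)k\leq 3\delta Nk,
\]
which proves (\ref{budget}).

Now let $m=\#(J)\geq 1$, take $j$ from Lemma~\ref{powers}, and put $\mu=\lambda^j$ and $\zeta_l=z(X_{lj})$. Martingale increments are orthogonal, $2mj\leq N$ and $|\mu|\leq 1$. Therefore
\[
V_x\geq\E_x\sum_{l=0}^{2m-1}|Z_{(l+1)j}-Z_{lj}|^2\geq\E_x\sum_{l=0}^{2m-1}|\zeta_{l+1}-\mu\zeta_l|^2 .
\]
By Lemma~\ref{loops} the last sum is at least $1/(32m)$ whenever the walk stays in $J$ up to time $N$.
\end{proof}

We next estimate the radial motion of the walk. Its inward drift at $x$ is
\[
b_x=\max\{r_x-(Ar)_x,0\}.
\]
We have $b_x\leq\delta$, because $(Ar)_x\geq|(Az)_x|=|\lambda|r_x$. For $0\leq h\leq 1/2$ put $f_x=\max\{r_x-1+h,0\}$ and
\begin{equation}\label{BR}
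B(h)=\sum_{x:\,r_x\geq 1-h}b_x,\qquad R(h)=\sum_{x,y}A_{x,y}(f_y-f_x)^2 .
\end{equation}

\begin{lemma}\label{radial}
We have $R(h)\leq 2hB(h)$. If $0<\tau\leq h$ then
\[
\sum_x\Prob_x\Big(\max_{t\leq N}|f(X_t)-f(X_0)|>\tau\Big)\leq\frac{12NhB(h)}{\tau^2}.
\]
\end{lemma}

\begin{proof}
Put $d=f-Af$. Then $d_x\leq b_x$ if $r_x\geq 1-h$, and $d_x\leq 0$ otherwise. Since $0\leq f\leq h$ we get $R(h)=2\sum_xf_xd_x\leq 2hB(h)$. Since $\sum_xd_x=0$ we also get $\sum_x|d_x|\leq 2B(h)$.

Write
\[
f(X_t)-f(X_0)=W_t-\sum_{u<t}d(X_u),
\]
so that $W_t$ is a martingale with $W_0=0$. By (\ref{stationary}),
\[
\sum_x\E_xW_N^2\leq NR(h)\leq 2NhB(h),\qquad \sum_x\E_x\sum_{u<N}|d(X_u)|\leq 2NB(h).
\]
Apply Kolmogorov's maximal inequality to the martingale and Markov's inequality to the drift, each at the level $\tau/2$. The resulting bound is $8NhB(h)/\tau^2+4NB(h)/\tau$, which suffices because $\tau\leq h$.
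\end{proof}

By a \emph{gap} we mean an open interval that contains none of the numbers $r_x$. If there were no sizeable gaps then many thin annuli would each trap the walk. By (\ref{stay}) each of them would use up a fixed amount of variance, and (\ref{budget}) does not allow this.

\begin{theorem}\label{gap}
If $0<h\leq 1/2$ then $[1-h,1]$ contains a gap of length at least
\[
\frac{h^2}{24\,n^{1/4}\,(h+NB(h))}.
\]
\end{theorem}

\begin{proof}
Put $M=\lfloor n^{1/12}\rfloor$, $\tau=h/M$ and $Q=12M^2NB(h)/h$. For $1\leq l\leq M$ let
\[
I_l=\{x:(l-1)\tau<f_x\leq l\tau\},\qquad m_l=\#(I_l).
\]
If $m_l<2Q+1$ for some $l$ then there is a gap of length at least $\tau/(2Q+2)$ in $[1-h,1]$. This proves the theorem, since $M^3\leq n^{1/4}$. We suppose that $m_l\geq 2Q+1$ for all $l$ and derive a contradiction.

For $1<l<M$ put $J_l=I_{l-1}\cup I_l\cup I_{l+1}$, and call $l$ good if $m_{l-1}\leq 2m_l$ and $m_{l+1}\leq 2m_l$. A walk that starts in $I_l$ stays in $J_l$ for as long as $|f(X_t)-f(X_0)|\leq\tau$. If $l$ is good and $\#(J_l)\leq n/2$, Lemma~\ref{radial} and (\ref{stay}) therefore give
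\[
\frac{m_l}{2}\leq m_l-Q\leq\sum_{x\in I_l}\Prob_x(X_0,\dots,X_N\in J_l)\leq 160\,m_l\sum_{x\in I_l}V_x .
\]
By (\ref{budget}) with $k=n$, there are at most $320\times 240$ such indices. At most six indices have $\#(J_l)>n/2$. So the set $G$ consisting of $1$, $M$ and the good indices has fewer than $10^5$ elements.

From any index outside $G$ we may move to a neighbouring index at which $m_l$ is more than doubled. Since $1\leq m_l\leq n$, we reach $G$ after at most $\log_2n$ moves. Hence $M\leq 10^5(2\log_2n+1)$, which is false for $n\geq 10^{100}$.
\end{proof}

Our first application of the theorem isolates the outer layer. We put $r_{n+1}=0$ and
\[
g=10^6/n .
\]

\begin{corollary}\label{layer}
There is a least index $k\leq n$ such that $r_k-r_{k+1}\geq g$. It satisfies
\[
1-r_k\leq 10^{-10}\qquad\mbox{and}\qquad k\geq n/20000 .
\]
\end{corollary}

\begin{proof}
We always have $NB(h)\leq Nn\delta\leq 79$. Theorem~\ref{gap} with $h=10^{-10}$ provides a gap in $[1-10^{-10},1]$ of length at least $10^{-24}n^{-1/4}\geq g$. Hence $k$ exists and the first inequality holds.

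Put $S=\{1,\dots,k\}$. The flow $\epsilon=\sum_{x\in S,\,y\notin S}A_{x,y}$ out of $S$ equals the flow into $S$, so
\[
k\delta\geq\sum_{x\in S}(r_x-(Ar)_x)=\sum_{x\notin S,\,y\in S}A_{x,y}r_y-\sum_{x\in S,\,y\notin S}A_{x,y}r_y\geq\epsilon g .
\]
Thus $N\epsilon\leq 79k/10^6\leq k/2$, and (\ref{stationary}) gives
\[
\sum_{x\in S}\Prob_x(X_0,\dots,X_N\in S)\geq k-N\epsilon\geq k/2 .
\]
If $k\leq n/2$ then Lemma~\ref{variance} yields $k/2\leq 32k\times 240k/n$, so that $k\geq n/15360$. The second inequality therefore holds in all cases.
\end{proof}

\section{The Spectrum for Large $n$}

Birkhoff's theorem \cite{B} states that every doubly stochastic matrix is a convex combination of permutation matrices. Equivalently, there is a random permutation $\sigma$ such that $\sigma(x)=y$ with probability $A_{x,y}$. We write $\E$ for the expectation with respect to $\sigma$, and ignore permutations of probability zero. The first lemma is well known and holds for every $n$.

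\begin{lemma}\label{unimodular}
Let $A$ be doubly stochastic and $Az=\zeta z$, where $|\zeta|=1$. If $z$ has exactly $m$ non-zero coordinates then $\zeta^m=1$.
\end{lemma}

\begin{proof}
Expanding the squares gives $\E\sum_x|z_{\sigma(x)}-\zeta z_x|^2=0$. So some permutation satisfies $z_{\sigma(x)}=\zeta z_x$ for all $x$. Multiply these equations over the support of $z$.
\end{proof}

We now return to the assumptions of Section~3. Let $k$ be given by Corollary~\ref{layer}, and put
\[
S=\{1,\dots,k\},\qquad h=1-r_k\leq 10^{-10},\qquad\beta=\pi/k .
\]
Note that $g\geq 50/k$. We define $f$, $B=B(h)$ and $R=R(h)$ as in (\ref{BR}) for this value of $h$, so that $B=\sum_{x\in S}b_x$. Our aim is to prove that $R=0$.

Since $\lambda$ is not an interior point of $\Pi_k$, (\ref{halfplanes}) provides an integer $p$ such that
\begin{equation}\label{outside}
\Re\lambda'\geq\cos\beta,\qquad\mbox{where }\lambda'=\lambda e^{-i\gamma},\quad\gamma=(2p+1)\beta .
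\end{equation}
For $x\in S$ we introduce the random variables
\[
w_x=e^{-i\gamma}z_{\sigma(x)}/z_x ,
\]
which satisfy $\E w_x=\lambda'$. Let $\chi=0$ if $\sigma(S)=S$, and $\chi=1$ otherwise. If $\chi=0$ then
\begin{equation}\label{product}
\prod_{x\in S}w_x=e^{-ik\gamma}=-1 .
\end{equation}
Finally put
\[
\Phi=\sum_{x\in S}(\cos\beta-\Re w_x),\qquad R_\sigma=\sum_{x\in S}(f_{\sigma(x)}-f_x)^2 .
\]
Then $\E\Phi=-k(\Re\lambda'-\cos\beta)\leq 0$ and $\E R_\sigma\leq R$. In the next two lemmas all sums and products are over $x\in S$.

\begin{lemma}\label{stable}
To each permutation $\sigma$ one can assign a sign $s=\pm1$ such that the quantities
\[
v_x=w_x-e^{is\beta},\qquad D=\frac{\chi}{k}+\sum|v_x|^2
\]
satisfy
\[
D\leq 40\Phi+1000R_\sigma\qquad\mbox{and}\qquad\Big|\sum v_x\Big|\leq 2kD .
\]
\end{lemma}

\begin{proof}
Put $\rho_x=\max\{r_{\sigma(x)},r_k\}/r_x$. Then $\rho_x\geq 1/2$ and $\rho_x-1=(f_{\sigma(x)}-f_x)/r_x$. Also $\prod\rho_x\leq 1$, because $r_1,\dots,r_k$ are the $k$ largest of the numbers $\max\{r_y,r_k\}$. Therefore
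\begin{equation}\label{rho}
\sum(\rho_x-1)\leq\sum(\rho_x-1-\log\rho_x)\leq\sum(\rho_x-1)^2\leq 4R_\sigma .
\end{equation}

Suppose first that $\chi=0$. Then $w_x=\rho_xe^{i\theta_x}$ with $|\theta_x|\leq\pi$, and $\sum\theta_x$ is an odd multiple of $\pi$ by (\ref{product}). Let $s$ be its sign and put $Y=\sum(\theta_x-s\beta)^2$. We apply Lemma~\ref{cosine} to the numbers $s\theta_x$, and then use (\ref{rho}) and $|\cos\theta_x-\cos\beta|\leq|\theta_x-s\beta|$. This gives
\begin{align*}
Y/10&\leq\sum(\cos\beta-\cos\theta_x)\\
&=\Phi+\cos\beta\sum(\rho_x-1)+\sum(\rho_x-1)(\cos\theta_x-\cos\beta)\\
&\leq\Phi+4R_\sigma+2\sqrt{R_\sigma Y}\\
&\leq\Phi+24R_\sigma+Y/20 .
\end{align*}
Hence $D\leq 2\sum(\rho_x-1)^2+2Y\leq 40\Phi+968R_\sigma$.

Suppose next that $\chi=1$, and take $s=1$. Put
\[
U=\sum(\rho_x-|w_x|),\qquad H=\sum(|w_x|-\Re w_x)\geq 0 .
\]
The terms of $U$ vanish when $\sigma(x)\in S$ and lie in $[g,1]$ otherwise, so $U\geq g\geq 50/k$. Since $k(1-\cos\beta)\leq 5/k$, we have
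\[
\Phi=U+H-\sum(\rho_x-1)-k(1-\cos\beta)\geq U/2+H-4R_\sigma .
\]
Moreover
\[
\sum|w_x-1|^2=\sum(|w_x|-1)^2+2H\leq 8R_\sigma+2U+2H .
\]
It follows that
\[
D\leq\frac1k+2k\beta^2+2\sum|w_x-1|^2\leq 5U+4H+16R_\sigma\leq 40\Phi+176R_\sigma .
\]
This proves the first inequality in both cases.

For the second we use $\sum|v_x|\leq\sqrt{kD}$, which suffices if $kD\geq 1/4$. If $kD<1/4$ then $\chi=0$. The numbers $t_x=e^{-is\beta}v_x$ then satisfy $\sum|t_x|\leq 1/2$, and $\prod(1+t_x)=1$ by (\ref{product}). So $\sum\log(1+t_x)$ is a multiple of $2\pi i$ of modulus at most $1$, and must vanish. Since $|t-\log(1+t)|\leq|t|^2$ for $|t|\leq 1/2$, we obtain $|\sum t_x|\leq D$.
\end{proof}

The number $\kappa=\E v_x=\lambda'-\E e^{is\beta}$ does not depend on $x\in S$, and its real part is $\Re\lambda'-\cos\beta$. Taking expectations in Lemma~\ref{stable} and using (\ref{outside}) gives
\begin{equation}\label{means}
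\E D\leq 1000R,\qquad 0\leq\Re\kappa\leq 25R/k,\qquad|\kappa|\leq 2000R .
\end{equation}
Let $s_0$ be the less probable value of $s$, choosing either in the case of a tie, and let $c\leq 1/2$ be its probability. We can now improve the bound $NB\leq 79$ by a factor of order $h$.

\begin{lemma}\label{drift}
We have $R\leq 2\times 10^5\,ch^2/k$ and $h+NB\leq 10^6h$.
\end{lemma}

\begin{proof}
Let $\iota$ be the indicator function of the event $s=s_0$, so that $s=s_0(2\iota-1)$. For $x\in S$,
\begin{align*}
\frac{(Ar)_x}{r_x}=\E|w_x|&\geq\E\,\Re(w_xe^{-is\beta})\\
&=1+\cos\beta\,\Re\kappa+\sin\beta\,\E[s\,\Im v_x]\\
&\geq 1-\beta\big(2\,\E[\iota|v_x|]+|\kappa|\big).
\end{align*}
We sum the resulting bounds on $b_x$, and use the Cauchy--Schwarz inequality and (\ref{means}), to obtain
\[
B\leq 2\beta\,\E\big[\iota\sqrt{kD}\,\big]+\pi|\kappa|\leq 200\sqrt{cR/k}+6300R .
\]
Now $R\leq 2hB$ by Lemma~\ref{radial}, and $h\leq 10^{-10}$. Hence $B\leq 300\sqrt{chB/k}$, which gives
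\begin{equation}\label{Bbound}
B\leq 10^5\,ch/k,\qquad R\leq 2\times 10^5\,ch^2/k .
\end{equation}

It remains to compare $c$ with $\delta$. We have $|\E e^{is\beta}|^2=1-4c(1-c)\sin^2\beta$. Both $\lambda'$ and $\E e^{is\beta}$ lie in the closed unit disc and have real part at least $\cos\beta$, so their imaginary parts are at most $\beta$ in modulus. Therefore, by (\ref{means}) and (\ref{Bbound}),
\[
2\delta\geq 1-|\lambda'|^2\geq 4c(1-c)\sin^2\beta-2\Re\kappa-2\beta|\kappa|\geq\frac{18c}{k^2}-\frac{13000R}{k}\geq\frac{16c}{k^2}.
\]
Thus $Nc/k\leq Nn\delta/8\leq 79/8$, and the second assertion follows from (\ref{Bbound}).
\end{proof}

\begin{theorem}\label{rigid}
Let $n\geq 10^{100}$, and let $\lambda$ be an $n$-exposed eigenvalue of an $n\times n$ doubly stochastic matrix $A$, with eigenvector $z$. Then the set of vertices at which $|z_x|$ is maximal has $k>n/2$ elements, and no edge joins it to its complement. It can be labelled by $\Z/k\Z$ in such a way that
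\[
A_{x,x+p}=1-t,\qquad A_{x,x+p+1}=t,\qquad z_x=\omega^xz_0\qquad(x\in\Z/k\Z),
\]
where $\omega=e^{2\pi i/k}$, $p$ is an integer and $0<t<1$. In particular $\lambda=(1-t)\omega^p+t\omega^{p+1}\in\Pi_k$.
\end{theorem}

\begin{proof}
We keep the notation above and show first that $R=0$. Suppose that $R>0$. Then $c>0$ and $h>0$ by Lemma~\ref{drift}. By the same lemma and Theorem~\ref{gap}, the interval $[1-h,1]=[r_k,r_1]$ contains a gap of length
\[
\ell\geq 10^{-8}n^{-1/4}h .
\]
The minimality of $k$ implies that $\ell<g$. Hence $h\leq 10^{14}n^{-3/4}$.

By (\ref{means}) and Lemma~\ref{drift} we have $\E[D+R_\sigma]\leq 10^9ch^2/k$. Each sign has probability at least $c$. So there are permutations $\sigma_+$ and $\sigma_-$, with signs $+1$ and $-1$, that both satisfy $D+R_\sigma\leq 10^9h^2/k$. For each of them
\[
k^2D\leq 10^9h^2n\leq 10^{37}n^{-1/2}<10^{-12},\qquad R_\sigma\leq 2\times 10^{13}h^2/n<\ell^2 .
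\]
The first bound shows that $\sigma_\pm(S)=S$, and that the corresponding ratios $w_x^\pm$ satisfy
\begin{equation}\label{pointwise}
|w_x^\pm-e^{\pm i\beta}|\leq 10^{-6}/k\qquad(x\in S).
\end{equation}
The second bound shows that neither permutation moves a vertex of $S$ across the gap.

The gap divides $S$ into two non-empty sets, each invariant under both permutations. One of them, say $S'$, has at most $k/2$ elements. Its invariance implies that
\[
\prod_{x\in S'}\frac{w_x^+}{w_x^-}=\prod_{x\in S'}\frac{z_{\sigma_+(x)}}{z_{\sigma_-(x)}}=1 .
\]
By (\ref{pointwise}), however, each factor has its argument in $(\beta,3\beta)$. The sum of these arguments lies in $(0,3\pi/2)$, which is a contradiction.

Therefore $R=0$. By (\ref{means}), $\kappa=0$ and $D$ vanishes identically. Every permutation that occurs thus preserves $S$, and it satisfies either $z_{\sigma(x)}=\omega^pz_x$ for all $x\in S$ or $z_{\sigma(x)}=\omega^{p+1}z_x$ for all $x\in S$, according as $s=-1$ or $s=1$. Let $t$ be the probability that $s=1$. Since $|\E e^{is\beta}|=|\lambda|<1$, we have $0<t<1$. The set $\{z_x:x\in S\}$ is consequently invariant under multiplication by $\omega$. It consists of at most $k$ non-zero points, so it is the vertex set of a regular $k$-gon centred at $0$. This gives the stated labelling, and shows that $S$ is the set on which $|z_x|$ is maximal. Finally $\lambda$ is an interior point of $\Pi_{2k}$, so $2k>n$.
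\end{proof}

\begin{theorem}\label{main}
If $n\geq 10^{100}$ then $\Omega_n=\Pi_1\cup\Pi_2\cup\dots\cup\Pi_n$.
\end{theorem}

\begin{proof}
Let $k\leq n$, and let $P$ be the $n\times n$ matrix of a permutation with one cycle of length $k$ that fixes all other points. Any convex combination $\sum_ja_jP^j$ is doubly stochastic and has the eigenvalue $\sum_ja_je^{2\pi ij/k}$. Hence $\Gamma_n\subseteq\Omega_n$.

Conversely let $\lambda\in\Omega_n$, so that $|\lambda|\leq 1$. If $|\lambda|=1$ then $\lambda\in\Gamma_n$ by Lemma~\ref{unimodular}. If $|\lambda|<1$ then either $\lambda$ is an interior point of some $\Pi_k$ with $k\leq n$, or it is $n$-exposed and Theorem~\ref{rigid} applies.
\end{proof}

The following corollary is the Boundary Conjecture of \cite{HJL} for large $n$.

\begin{corollary}
If $n\geq 10^{100}$ then every boundary point of $\Omega_n$ is an eigenvalue of a convex combination of two $n\times n$ permutation matrices.
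\end{corollary}

\begin{proof}
The point lies on the boundary of some $\Pi_k$ with $k\leq n$. It is therefore an eigenvalue of $(1-t)P^p+tP^{p+1}$ for some $p$ and $t$.
\end{proof}

\section{Some Examples}

The first example translates the results into the language of graphs. The other two show that neither the condition on the column sums nor a lower bound on $n$ can be omitted from Theorem~\ref{main}.

\begin{example}[regular graphs]
Consider a directed graph on $n\geq 10^{100}$ vertices in which every indegree and outdegree equals $d$. By Theorem~\ref{main} the spectrum of its adjacency matrix lies in $d\,\Gamma_n$. If there are no multiple edges and $d\geq 3$ then the structure in Theorem~\ref{rigid} cannot occur. Every eigenvalue of modulus less than $d$ is then an interior point of one of the polygons $d\,\Pi_k$, $k\leq n$. For $d=2$, a cycle with a loop at each vertex has the eigenvalue $1+e^{2\pi i/n}$, which lies on the boundary of $2\,\Gamma_n$.
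\end{example}

\begin{example}[one long channel]
Give weight $1$ to the edges $1\to 2\to\dots\to n$, and weight $1/2$ to the edges $n\to 1$ and $n\to 2$. This graph consists almost entirely of one channel in the sense of \cite{DI}, and it is one of the classical extremal examples for Karpelevich's theorem. All row sums equal $1$, as do all but two of the column sums.

The eigenvalues are the solutions of $2\lambda^n=1+\lambda$. One of them is $\lambda=e^u$, where $u$ is the small solution of $(n-\frac12)u=2\pi i+\log\cosh(u/2)$. Thus
\[
u=\frac{2\pi i}{n-1/2}-\frac{\pi^2}{2n^3}+O(n^{-4}).
\]
By (\ref{ray}), the ray through $\lambda$ leaves $\Pi_n$ and $\Pi_{n-1}$ at points of modulus $1-(\pi^2+o(1))/n^3$. It leaves each smaller polygon $\Pi_k$ sooner, through the side joining $1$ to $e^{2\pi i/k}$. Hence $\lambda\notin\Gamma_n$ for all large $n$.
\end{example}

\begin{example}[$n=5$]\label{five}
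The counterexample of Mashreghi and Rivard \cite{MR} is
\[
A=\frac12\left(\begin{array}{ccccc}
0&0&0&2&0\\
0&0&1&0&1\\
0&1&1&0&0\\
0&1&0&0&1\\
2&0&0&0&0
\end{array}\right).
\]
Its eigenvalues other than $1$ solve $4\lambda^4+2\lambda^3+\lambda^2-\lambda-1=0$, and the root $\lambda\approx-0.279+0.764i$ lies just outside $\Gamma_5$. The coordinates of its eigenvector have moduli of roughly $1$, $0.8$, $0.7$, $0.5$ and $0.2$, so there is no well-separated outer layer.
\end{example}

\section{Eigenvalues Near the Unit Circle}

We finally show that all counterexamples to the conjecture, of whatever size, stay a fixed distance away from the unit circle. The middle part of the proof is the invariant polygon method of Dmitriev and Dynkin \cite{DD}.

\begin{theorem}\label{near}
There exists $\eta>0$ such that, for every $n\geq 1$, each $\lambda\in\Omega_n$ with $|\lambda|>1-\eta$ lies in $\Gamma_n$.
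\end{theorem}

\begin{proof}
We know that $\Omega_n=\Gamma_n$ for $n\leq 3$ by \cite{PM}, and for $n\geq 10^{100}$ by Theorem~\ref{main}. It therefore suffices to treat one fixed $n\geq 4$. Suppose that $A_\nu z^{(\nu)}=\lambda_\nu z^{(\nu)}$, where the $A_\nu$ are $n\times n$ and doubly stochastic, $\max_x|z_x^{(\nu)}|=1$, $\lambda_\nu\notin\Gamma_n$ and $|\lambda_\nu|\to 1$. After passing to a subsequence we may assume that $A_\nu$ converges, $z^{(\nu)}\to z$ and $\lambda_\nu\to\zeta$. By Lemma~\ref{unimodular}, $\zeta$ is a root of unity whose order $q$ divides the size of the support $S$ of $z$. Put
\[
k=q\lfloor n/q\rfloor\geq 3,\qquad\beta=\pi/k,\qquad\omega=e^{2i\beta}.
\]
Then $\#(S)\leq k$, and $\zeta$ is a vertex of $\Pi_k$.

Write $\lambda_\nu=\zeta\exp(-a_\nu+it_\nu)$, where $a_\nu\geq 0$ and $t_\nu\to 0$. We have $t_\nu\neq 0$ because $\lambda_\nu\notin\Pi_k$. By taking a subsequence, and complex conjugates if necessary, we may assume that $0<t_\nu<2\beta$. Let $\zeta=\omega^p$ and $\gamma=(2p+1)\beta$. The condition $\lambda_\nu\notin\Pi_k$ now reads
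\begin{equation}\label{strict}
\Re(\lambda_\nu e^{-i\gamma})=e^{-a_\nu}\cos(t_\nu-\beta)>\cos\beta .
\end{equation}
This implies that $a_\nu\leq t_\nu\tan\beta$, so we may assume that $a_\nu/t_\nu\to\tan\psi$, where $0\leq\psi\leq\beta$.

Let $K_\nu$ and $K$ be the convex hulls of the coordinates of $z^{(\nu)}$ and $z$. The eigenvalue equation implies that $\lambda_\nu^jK_\nu\subseteq K_\nu$ for all $j\geq 0$. Taking $j=q\lfloor t/(qt_\nu)\rfloor$ and letting $\nu\to\infty$ gives
\[
e^{t(i-\tan\psi)}K\subseteq K\qquad\mbox{for all }t\geq 0 .
\]
In particular $0$ is an interior point of $K$, so $K$ has $m\leq\#(S)\leq k$ vertices. Label them $u_1,\dots,u_m$ anticlockwise, put $u_{m+1}=u_1$, and let $\phi_l=\arg(u_{l+1}/u_l)\in(0,\pi)$. The spiral starting at $u_l$ has initial direction $ie^{i\psi}u_l$, which cannot point to the right of the side from $u_l$ to $u_{l+1}$. This says that
\[
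|u_{l+1}|\cos(\phi_l-\psi)\geq|u_l|\cos\psi .
\]
We multiply these inequalities, and use $\sum_l\phi_l=2\pi$ and the strict concavity of $\log\cos$ on $(-\pi/2,\pi/2)$. The result is $\cos(2\pi/m-\psi)\geq\cos\psi$, whence $\pi/m\leq\psi\leq\pi/k$. So $m=\#(S)=k$ and equality holds throughout, which makes $K$ a regular $k$-gon centred at $0$. We label $S$ by $\Z/k\Z$ so that $z_x=\omega^xz_0$.

For a permutation $\sigma$ of the $n$ vertices and a vector $v$, define
\[
Q_\sigma(v)=\sum_{x\in S}\Big(|v_x|^2\cos\beta-\Re\big(e^{-i\gamma}v_{\sigma(x)}\overline{v_x}\big)\Big).
\]
Every term of $Q_\sigma(z)$ is non-negative. If $Q_\sigma(z)>0$ then $Q_\sigma(z^{(\nu)})>0$ for all large $\nu$. If $Q_\sigma(z)=0$ then $\sigma$ maps each $x\in S$ to $x+p$ or $x+p+1$. Being injective, it makes the same choice for all $x$. Its restriction to $S$ is then a unitary matrix whose eigenvalues are $k$th roots of unity, and so $Q_\sigma(v)\geq 0$ for every $v$ by (\ref{halfplanes}).

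Thus for large $\nu$ we have $Q_\sigma(z^{(\nu)})\geq 0$ for all $\sigma$. Averaging over a Birkhoff decomposition of $A_\nu$ yields
\[
\big(\cos\beta-\Re(\lambda_\nu e^{-i\gamma})\big)\sum_{x\in S}|z_x^{(\nu)}|^2\geq 0,
\]
which contradicts (\ref{strict}).
\end{proof}

This compactness argument does not give a value for $\eta$. Example~\ref{five} shows that it must be less than $0.19$.

\begin{thebibliography}{9}

\bibitem{B} G. Birkhoff, Tres observaciones sobre el \'algebra lineal, Univ. Nac. Tucum\'an Rev. Ser. A 5 (1946), 147--151.

\bibitem{DI} E. B. Davies and P. A. Incani, Spectral properties of matrices associated with some directed graphs, Proc. London Math. Soc. (3) 100 (2010), 55--90.

\bibitem{DD} N. Dmitriev and E. Dynkin, On characteristic roots of stochastic matrices, Izv. Akad. Nauk SSSR Ser. Mat. 10 (1946), 167--184.

\bibitem{HJL} A. Harlev, C. R. Johnson and D. Lim, The doubly stochastic single eigenvalue problem: a computational approach, Exp. Math. 31 (2022), 936--945.

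\bibitem{K} F. I. Karpelevich, On the characteristic roots of matrices with nonnegative elements, Izv. Akad. Nauk SSSR Ser. Mat. 15 (1951), 361--383.

\bibitem{LPK} J. Levick, R. Pereira and D. W. Kribs, The four-dimensional Perfect--Mirsky conjecture, Proc. Amer. Math. Soc. 143 (2015), 1951--1956.

\bibitem{MR} J. Mashreghi and R. Rivard, On a conjecture about the eigenvalues of doubly stochastic matrices, Linear Multilinear Algebra 55 (2007), 491--498.

\bibitem{PM} H. Perfect and L. Mirsky, Spectral properties of doubly-stochastic matrices, Monatsh. Math. 69 (1965), 35--57.

\end{thebibliography}

\end{document}
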